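# Public Projects, Noisy Square Roots, and Tight Limits on Border's Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gopalan, Nisan and Roughgarden showed that Border's characterization of feasible interim allocation rules does not extend to public projects and three other simple settings, unless the polynomial hierarchy collapses. We prove an unconditional form of this barrier. For a public project with $|V|$ type profiles and any full-support prior, every linear or semidefinite program describing the feasible interim rules has size $|V|^{\Omega(1)}$. The brute-force linear program is therefore optimal up to a polynomial, and the polytope of Chow parameters has extension complexity $2^{\Theta(n)}$. The bound extends to single-minded bidders, unit-demand bidders, and approximate descriptions. We also determine the exact hypothesis of the original result: each of its four settings has a generalized Border's theorem if and only if $\mathsf{NP}=\mathsf{PP}$.

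## 1 Introduction

Toss $n$ fair coins. Someone hands us $n+1$ numbers and claims that they are the probability of an event $E$ and its conditional probabilities given heads on each coin. An obvious linear program checks the claim, with one variable for each of the $2^n$ outcomes. Could a clever choice of auxiliary variables give a much smaller program?

There is reason to hope so. Suppose that we ask instead about disjoint events $E_1,\dots,E_n$, where $E_i$ has prescribed probabilities given coin $i$. The obvious program is just as large, yet one of polynomial size exists [1, 5]. We show that for the single event $E$ there is no such shortcut, even with semidefinite constraints and arbitrary real coefficients.

### 1.1 Relevance to Mechanism Design

Read the coins as the private types of $n$ players. The disjoint events say who wins a single item, while the event $E$ says whether a public project is built. In both cases the conditional probabilities form the *interim allocation rule*. Revenue, welfare and Bayesian incentive constraints depend on the allocation only through this rule, so a good description of the feasible interim rules makes mechanism design tractable. Border [3] found one for single-item auctions.

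Gopalan, Nisan and Roughgarden [11], henceforth GNR, call a description by short, efficiently recognizable linear inequalities a *generalized Border's theorem*. They rule out such theorems for public projects, single-minded bidders, unit-demand multi-item auctions and graphical matroids, assuming $\mathsf{P}^{\#\mathsf P}\ne\mathsf{P}^{\mathsf{NP}}$. They remark that the same assumption excludes efficient optimization through polynomial-size extended formulations. We ask whether these conclusions need an assumption, and how large a formulation must be.

### 1.2 Summary of Results: Tight Limits on Border's Theorem

For formulations, no assumption is needed. Our main result is Theorem 4.1:

> *There is an absolute constant $c>0$ such that, in every public project environment with set $V$ of type profiles, the smallest linear or semidefinite formulation of the feasible interim rules has size between $|V|^c$ and $2|V|$.*

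With $n$ players and $k$ types each, the answer is $k^{\Theta(n)}$ for every full-support prior. The lower bound carries over to single-minded and unit-demand bidders (Corollary 4.5). If an additive error $\varepsilon$ is allowed, size $\Omega(\min\{2^n,1/\varepsilon\}^c)$ is still necessary (Theorem 4.4). Thus the polynomial dependence on $1/\varepsilon$ in the approximate Border's theorems of [6] cannot be improved to a subpolynomial one.

For generalized Border's theorems, an assumption is needed, and Theorem 3.2 identifies it:

> *Each of the four settings has a generalized Border's theorem if and only if $\mathsf{NP}=\mathsf{PP}$.*

GNR's hypothesis implies $\mathsf{NP}\neq\mathsf{PP}$, so this strengthens their result as far as possible.

Two questions remain open. Our constant $c$ is tiny, and we do not know its best value. We also have no unconditional size bound for graphical matroids.

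### 1.3 Summary of Results: Boolean Function Analysis

GNR observed that the interim rules of a public project with uniform binary types are equivalent to the Chow parameters of functions $\{0,1\}^n\to[0,1]$. The polytope of Chow parameters therefore has linear and semidefinite extension complexity $2^{\Theta(n)}$ (Corollary 5.1).

Boolean function analysis also supplies our main tool. After a constant amount of noise, every positive semidefinite matrix-valued function on the cube has a square root whose Fourier degree has a small exponential moment (Theorem 5.2).

### 1.4 Related Work

Alaei et al. [1] and Cai, Daskalakis and Weinberg [5] give compact formulations for single-item auctions and some extensions. After GNR, Dughmi and Xu [8] proved related $\#\mathsf P$-hardness results for Bayesian persuasion. Diakonikolas and Pavlou [7] proved hardness of inverse power index problems. Lang and Mishra [14] showed that symmetric voting rules escape the barrier. We know of no earlier unconditional superpolynomial bound for the public project polytope.

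Unconditional bounds for other polytopes have a long history. Fiorini et al. [9] proved them for correlation and traveling salesman polytopes, and Avis and Tiwary [2] for subset-sum polytopes. Göös, Jain and Watson [10] reached $2^{\Omega(n/\log n)}$ in dimension $n$. These results concern linear programs. Lee, Raghavendra and Steurer [15] treated semidefinite programs by testing a factorization against a low-degree pseudo-density, and we follow that plan.

Two recent papers are closest to our analytic argument. Kothari and Lin [13] prove $\exp(\Omega(n/\log^2 n))$ bounds for constraint satisfaction. The idea of applying noise to one factor and bounding the Fourier moments of a square root is theirs. Their $k$-th moment bound is $O(k\log^2k)^k$ at any fixed noise rate. Theorem 5.2 has no logarithmic loss at linear degree, but needs heavy noise.

A preprint of OpenAI [17] proves a $2^{\Omega(k)}$ semidefinite bound for perfect matchings in $K_k$. It controls a weighted Gram matrix one coordinate at a time, as we do. It uses the Frobenius norm and orthogonal splittings, whereas we use a Schatten norm with exponent near one and a two-point inequality. Combined with the embedding in Section 4, its stated theorem would give $2^{\Omega(\sqrt n)}$ for $n$ players. Its instances are built from constant-size cells, so its proof should offer another route to $2^{\Omega(n)}$. Our proofs do not rely on the results of either paper.

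## 2 Preliminaries

### 2.1 Environments and Interim Rules

An environment $\mathcal E$ has $n$ players with independent types $v_i\in V_i$. Each $V_i$ is finite, and each type has probability $f_i(v_i)>0$. Write $V=\prod_iV_i$. There is a family $\mathcal F$ of feasible outcomes. An outcome $\omega$ is a 0/1 vector whose block $\omega_i$ records what player $i$ receives. The four settings of GNR are the following.

1. *Public projects:* everyone is served or no one is.
2. *Single-minded bidders:* each player wants a known bundle, and the winners' bundles must be disjoint.
3. *Unit-demand multi-item auctions:* the outcomes are the matchings between players and items.
4. *Graphical matroids:* the players are the edges of a multigraph, and the outcomes are its forests.

An ex post rule $\xi:V\to\operatorname{conv}\mathcal F$ has interim rule $y_i(v_i)=\mathbf E[\xi_i(v)\mid v_i]$. The feasible interim rules form a polytope $P(\mathcal E)$. Optimizing separately for each profile gives

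$$h_{\mathcal E}(a):=\max_{y\in P(\mathcal E)}\sum_{i,v_i}f_i(v_i)\langle a_i(v_i),y_i(v_i)\rangle=\mathbf E_v\max_{\omega\in\mathcal F}\sum_i\langle a_i(v_i),\omega_i\rangle. \tag{1}$$

### 2.2 Public Projects Inside Other Environments

**Lemma 2.1.** *Let $\omega^0,\omega^1$ be the endpoints of an edge of $\operatorname{conv}\mathcal F$, and let $J=\{i:\omega^0_i\ne\omega^1_i\}$. The public project polytope of the players in $J$ is an affine image of the intersection of $P(\mathcal E)$ with one linear equation.*

*Proof.* Choose a linear function $\phi$ whose maximum $\gamma$ over $\mathcal F$ is attained exactly at $\omega^0$ and $\omega^1$. The equation $\mathbf E\,\phi(\xi(v))=\gamma$ is linear in $y$. It holds exactly when $\xi(v)=\omega^0+g(v)(\omega^1-\omega^0)$ for some $g:V\to[0,1]$. For $i\in J$, a fixed coordinate of $y_i(v_i)$ then equals $\mathbf E[g\mid v_i]$ or $1-\mathbf E[g\mid v_i]$. Averaging $g$ over the types outside $J$ does not change these numbers. ∎

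We use two examples in which $J$ contains every player.

* **Single-minded bidders on a cycle.** Let $n\ge4$ be even, and let player $i$ want the items $\{i,i+1\}$ modulo $n$. The number of winners is maximized only by the odd players and by the even players.
* **Unit-demand bidders with $n\ge2$ items.** Count the players $i$ who receive item $i$ or $i+1$ modulo $n$. This count is maximized only by the matchings $i\mapsto i$ and $i\mapsto i+1$.

### 2.3 Formulations and PSD Rank

Let $\mathbb S^r_+$ be the cone of real positive semidefinite (PSD) $r\times r$ matrices. A *formulation of size $r$* of a convex set $K$ expresses it as an affine image of $\mathcal A\cap\mathbb S_+^r$, where $\mathcal A$ is an affine subspace. Write $\operatorname{size}(K)$ for the least such $r$.

A linear program for a bounded set, with $r$ inequalities and any number of auxiliary variables and equations, is the special case of diagonal matrices. Taking affine images and adding equations do not increase the size. Size is subadditive under Minkowski sums.

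The *PSD rank* of a nonnegative matrix $M$ is the least $r$ for which $M(s,x)=\operatorname{tr}(A_sQ_x)$ with $A_s,Q_x\in\mathbb S^r_+$. The next two facts are standard (see [9, 12] and [4, 15], respectively). Appendix A proves them in the form we need.

**Lemma 2.2.** *If $y_s\in K$ and the affine functions $\lambda_x$ are nonnegative on $K$, then the matrix $(\lambda_x(y_s))$ has PSD rank at most $\operatorname{size}(K)+1$.*

**Lemma 2.3.** *A nonzero matrix $M$ of PSD rank $r$ has a factorization of order $r$ with $A_s\preceq rI$ and $\operatorname{tr}Q_x\le\max M$ for all $s,x$.*

## 3 Generalized Border's Theorems and Counting

### 3.1 The Exact Hypothesis

In this section all data are rational.

**Definition 3.1** ([11]). A setting has a *generalized Border's theorem* if each of its environments $\mathcal E$ has a system $\mathcal L(\mathcal E)$ of linear inequalities such that:

1. its solution set is $P(\mathcal E)$;
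2. membership of an inequality in $\mathcal L(\mathcal E)$ is decidable in polynomial time;
3. each inequality has length polynomial in the description of $\mathcal E$.

**Theorem 3.2.** *Each of the four settings has a generalized Border's theorem if and only if $\mathsf{NP}=\mathsf{PP}$.*

The condition is equivalent to $\mathsf{NP}=\mathsf P^{\#\mathsf P}$. Indeed, $\mathsf{NP}\subseteq\mathsf{PP}\subseteq\mathsf P^{\mathsf{PP}}=\mathsf P^{\#\mathsf P}$. If $\mathsf{NP}=\mathsf{PP}$, then $\mathsf{NP}$ is closed under complement, so $\mathsf P^{\mathsf{PP}}=\mathsf{NP}$.

We first restate Definition 3.1. For a given setting, let BOUND be the language of triples $(\mathcal E,a,b)$ with $h_{\mathcal E}(a)\le b$.

**Lemma 3.3.** *A setting has a generalized Border's theorem if and only if its* BOUND *language is in $\mathsf{NP}$.*

*Proof.* Suppose that the systems $\mathcal L(\mathcal E)$ exist. By linear programming duality, every valid inequality follows from a nonnegative combination of polynomially many members of $\mathcal L(\mathcal E)$, with multipliers of polynomial length. This is an $\mathsf{NP}$ certificate.

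Conversely, suppose that BOUND is in $\mathsf{NP}$. The vertices of $P(\mathcal E)$ come from deterministic rules, so they have polynomial length. Hence $P(\mathcal E)$ is described by inequalities of some fixed polynomial length [19, Theorem 10.2], whose coefficients we may take to be coprime integers.

For every valid inequality of this kind and every witness $\sigma$ of its validity, put into $\mathcal L(\mathcal E)$ the inequality multiplied by the integer with binary expansion $1\sigma$. To recognize a member, compute the greatest common divisor of its coefficients, divide by it, read off $\sigma$, and run the verifier. ∎

### 3.2 From Upper Bounds to Exact Values

Lemma 3.3 certifies only upper bounds, while the hardness results of GNR concern exact values. We close this gap in the manner of inductive counting. Suppose that

$$H=\textstyle\sum_j\lambda_jH_j,\qquad\lambda_j>0, \tag{2}$$

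where $H$ and the $\lambda_j$ are known, and each $H_j$ has the form $h_{\mathcal E}(a)$. A nondeterministic machine can guess numbers $b_j$, verify that $H_j\le b_j$, and check that $\sum_j\lambda_jb_j=H$. Only the true values pass. It therefore suffices to reach a hard instance from an easy one by polynomially many such steps.

We use two problems that are $\#\mathsf P$-hard under Turing reductions:

* computing $\operatorname{Kh}(\alpha)=\mathbf E_{x\in\{\pm1\}^n}|\langle\alpha,x\rangle|$ for an integer vector $\alpha$ [11, Lemma 4.4];
* computing the expected rank of a uniformly random edge subset of a multigraph [11, Theorem 4.9].

*Proof of Theorem 3.2.* Suppose that $\mathsf{NP}=\mathsf P^{\#\mathsf P}$. After clearing denominators, (1) is a sum over profiles of nonnegative integers, each computable in polynomial time with an $\mathsf{NP}$ oracle. Such sums lie in $\#\mathsf P^{\mathsf{NP}}\subseteq\mathsf{FP}^{\#\mathsf P}$ [20]. So BOUND is in $\mathsf{NP}$, and Lemma 3.3 applies.

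For the other direction, we show that a generalized Border's theorem lets a nondeterministic polynomial-time machine verify the exact value of a $\#\mathsf P$-hard function. Guessing and verifying every oracle answer then gives $\mathsf P^{\#\mathsf P}\subseteq\mathsf{NP}$.

*Public projects.* We may assume that $n\ge2$ and all $\alpha_i>0$. Put $t=\sum_i\alpha_i$. For finite sets of integers $Z_i$, define

$$\Phi(Z_1,\dots,Z_n)=\sum_{z\in Z_1\times\dots\times Z_n}\max\Big\{0,\;t-\sum_iz_i\Big\}.$$

When $Z_i=\{0,2\alpha_i\}$ for all $i$, this equals $2^{n-1}\operatorname{Kh}(\alpha)$.

Call a set *simple* if it has two elements or is an interval whose size is a power of two. A simple set is a one-to-one affine image of a Boolean cube. By (1), the value of $\Phi$ on simple sets is therefore $2^kh_{\mathcal E}(a)$ for an explicit public project with $k$ uniform binary players. The constant term is added to both values of $a_1$.

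Let $L>2\max_i\alpha_i$ be a power of two, and start with every $Z_i=\{0,\dots,L-1\}$. Here $\Phi$ is the coefficient of $X^{t-1}$ in $(1-X^L)^n/(1-X)^{n+2}$, which is

$$\sum_{j\ge0:\ jL<t}(-1)^j\binom nj\binom{t-jL+n}{n+1}.$$

This is computable in polynomial time. Now, for $i=1,\dots,n$ in turn, partition $Z_i$ into $\{0,2\alpha_i\}$ and $O(\log L)$ simple intervals. Apply (2), and continue with $Z_i=\{0,2\alpha_i\}$. The last step yields $\operatorname{Kh}(\alpha)$.

*Single-minded and unit-demand bidders.* Pad a public project with dummy players so that it has an even number of players, at least four. Take the corresponding example of Section 2.2, and append the equation of Lemma 2.1 to its system $\mathcal L$. Duality now gives certificates for the BOUND language of public projects, so the previous case applies.

*Graphical matroids.* Give each edge two equally likely types. The choices $a_e=(0,1)$, $(0,0)$ and $(1,1)$ make edge $e$ random, absent and present, respectively. Then (1) is the expected rank.

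Delete the loops of the input multigraph. Enlarge it so that every pair of its $N$ vertices is joined by the same number $k$ of random edges, and put $\eta=2^{-k}$. The expected rank is now

$$N-\sum_{j=1}^N\binom Njc_j\,\eta^{j(N-j)},$$

where $c_j$ is the probability that $j$ given vertices induce a connected subgraph. The $c_j$ are computed from the recurrence $\sum_{i=1}^j\binom{j-1}{i-1}c_i\,\eta^{i(j-i)}=1$.

The expected rank with $e$ random is the average of its values with $e$ absent and with $e$ present. So (2) lets us remove the added edges one at a time. ∎

## 4 The Size of Formulations

### 4.1 Public Projects

**Theorem 4.1.** *There is an absolute constant $c>0$ such that every public project environment satisfies*

$$|V|^c\le\operatorname{size}(P(\mathcal E))\le2|V|.$$

*The upper bound is attained by a linear program.*

The upper bound comes from the constraints $0\le g(v)\le1$, where $g(v)$ is the probability of building at profile $v$. For the lower bound we consider a threshold rule with many ties. Any formulation must describe the ways of breaking these ties, and the next proposition says that this can be expensive. We prove it in Section 5.3. Write $\|W\|_1$ for the sum of the absolute values of the coefficients of an affine function $W$.

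**Proposition 4.2.** *There are absolute constants $\theta\in(0,1)$ and $B,\kappa\in\mathbb N$ such that the following holds for all large $\ell$, with $N=\kappa\ell$ and $m=N/B$. There are an affine function $W$ with integer coefficients and $\|W\|_1\le4^N$, with zero set $\mathcal S\subseteq\{0,1\}^N$, and a set $\mathcal G\subseteq\{\pm1\}^N$, such that:*

1. *$\langle x,s\rangle/m\le\theta$ for all $s\in\mathcal S$ and $x\in\mathcal G$;*
2. *the matrix $M(s,x)=2\theta-\langle x,s\rangle/m$ on $\mathcal S\times\mathcal G$ has PSD rank at least $2^\ell$.*

For a full-support distribution $\mu$ on $\{0,1\}^N$, put $\mu_0=\min_u\mu(u)$ and

$$C_\mu=\big\{\mathbf E_{u\sim\mu}[g(u)\,(1,u)]\ :\ g:\{0,1\}^N\to[0,1]\big\}\subseteq\mathbb R^{N+1}.$$

**Lemma 4.3.** *Let $N=\kappa\ell$ with $\ell$ large. Suppose that $K\supseteq C_\mu$ is convex and that each point of $K$ is within $\ell_\infty$-distance $\mu_08^{-N}$ of $C_\mu$. Then $\operatorname{size}(K)\ge2^\ell-1$.*

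*Proof.* For $x\in\mathcal G$ define the affine function

$$a_x(u)=(B+2)W(u)+\langle x,u\rangle/m-\theta,$$

and identify it with its coefficient vector. On the cube we have $|\langle x,u\rangle/m-\theta|\le B+1$, so $a_x$ has the sign of $W$ outside $\mathcal S$. On $\mathcal S$ it is nonpositive. Hence

$$h_x:=\max_{y\in C_\mu}\langle a_x,y\rangle=\sum_{u:\,W(u)>0}\mu(u)a_x(u).$$

For large $N$ we have $\|a_x\|_1\le\theta8^N$. It follows that

$$\lambda_x(y)=\theta+\big(h_x-\langle a_x,y\rangle\big)/\mu_0$$

is nonnegative on $K$.

For $s\in\mathcal S$, let $g_s$ equal $1$ where $W>0$, equal $\mu_0/\mu(s)$ at $s$, and vanish elsewhere. Its point $y_s\in C_\mu$ satisfies $\langle a_x,y_s\rangle=h_x+\mu_0a_x(s)$. Thus $\lambda_x(y_s)=M(s,x)$, and the claim follows from Lemma 2.2 and Proposition 4.2. ∎

*Proof of Theorem 4.1.* Put $k_i=\lfloor\log_2|V_i|\rfloor$, and fix a surjection $V_i\to\{0,1\}^{k_i}$ for each $i$. This produces $k=\sum_ik_i\ge\frac12\log_2|V|$ bits. Let $\ell=\lfloor k/\kappa\rfloor$, and let $u(v)$ consist of $N=\kappa\ell$ of these bits. Its distribution $\mu$ has full support.

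Each bit depends on the type of one player, so $\mathbf E[g(v)(1,u(v))]$ is a linear function of the interim rule. Replacing $g$ by $\mathbf E[g\mid u]$ shows that this linear function maps $P(\mathcal E)$ onto $C_\mu$. Lemma 4.3 gives $\operatorname{size}(P(\mathcal E))\ge2^\ell-1$ once $|V|$ exceeds an absolute constant.

For the remaining values of $|V|$, note that a bounded set with more than one point has size at least $2$, and decrease $c$. ∎

The proof does not use independence, so it also covers correlated priors of full support.

### 4.2 Approximate Formulations

Call $K$ an *$\varepsilon$-approximation* of $P$ if every point of either set is within $\ell_\infty$-distance $\varepsilon$ of a point of the other. With two types per player, the sampling method of [6] gives $\varepsilon$-approximations of size $\operatorname{poly}(n,1/\varepsilon)$.

**Theorem 4.4.** *There is an absolute constant $c>0$ such that, for a public project with $n$ uniform binary players and $0<\varepsilon<1$, every $\varepsilon$-approximation $K$ of $P(\mathcal E)$ has size $\Omega(\min\{2^n,1/\varepsilon\}^c)$.*

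*Proof.* We may assume that $\min\{2^n,1/\varepsilon\}$ is large. Take the largest $N=\kappa\ell\le n$ with $2\varepsilon\le16^{-N}$. The map

$$y\mapsto\tfrac12\big(y_1(0)+y_1(1),\;y_1(1),\dots,y_N(1)\big)$$

sends $P(\mathcal E)$ onto $C_\mu$ with $\mu$ uniform, and it does not increase $\ell_\infty$-distances.

Add the cube $[-\varepsilon,\varepsilon]^{N+1}$ to the image of $K$. The result contains $C_\mu$ and lies within distance $2\varepsilon\le\mu_08^{-N}$ of it. Lemma 4.3 gives $\operatorname{size}(K)+2N+2\ge2^\ell-1$. Finally, $\ell=\Omega(\min\{n,\log(1/\varepsilon)\})$. ∎

### 4.3 Single-Minded and Unit-Demand Bidders

Lemma 2.1 and Theorem 4.1 give an obstruction that can be read off the set of outcomes.

**Corollary 4.5.** *If the endpoints of an edge of $\operatorname{conv}\mathcal F$ differ for every player in $J$, then*

$$\operatorname{size}(P(\mathcal E))\ge\Big(\prod_{i\in J}|V_i|\Big)^c.$$

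*In particular, the size is at least $|V|^c$ for single-minded bidders on an even cycle, and for $n$ unit-demand bidders with $n$ items.*

In both examples $\operatorname{conv}\mathcal F$ is a bipartite matching polytope, so the brute-force program has size $O(n^2|V|)$. The bound is therefore polynomially tight when every player has at least two types.

### 4.4 Matroid Environments

An edge of a matroid polytope changes at most two players, so Corollary 4.5 gives no superpolynomial bound. Some matroid environments do need exponential linear programs. This is because $P(\mathcal E)$ projects onto $\operatorname{conv}\mathcal F$, and some matroid polytopes need them [18]. For graphical matroids, Theorem 3.2 applies, but we leave the unconditional size question open.

## 5 Connections to Boolean Function Analysis

### 5.1 The Polytope of Chow Parameters

The Chow parameters of $g:\{0,1\}^n\to[0,1]$ are $\mathbf E\,g$ and $2\mathbf E[gu_i]-\mathbf E\,g$ for $i\in[n]$. They form a polytope $\mathcal C_n$, which is affinely isomorphic to $P(\mathcal E)$ for a public project with $n$ uniform binary players.

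**Corollary 5.1.** *The smallest linear and semidefinite formulations of $\mathcal C_n$ both have size $2^{\Theta(n)}$.*

The rest of this section proves Proposition 4.2.

### 5.2 Square Roots of Noisy Functions

For $x\in\{\pm1\}^N$ write $\chi_S(x)=\prod_{i\in S}x_i$. Fourier coefficients of matrix-valued functions are taken entrywise, and $\|\cdot\|$ is the Frobenius norm. The noise operator $T_\rho$ multiplies $\chi_S$ by $\rho^{|S|}$. Equivalently, it averages over independent flips of the coordinates, each with probability $(1-\rho)/2$. Fix

$$q\ge2,\qquad p=\frac q{q-1},\qquad\rho=\frac1{6\sqrt q}.$$

**Theorem 5.2.** *Let $Q:\{\pm1\}^N\to\mathbb S^r_+$. There is a matrix-valued function $F$ with $F(x)^{\mathsf T}F(x)=T_\rho Q(x)$ for all $x$, and*

$$\sum_S2^{|S|}\|\hat F(S)\|^2\le r^{1/q}\,e^{2^{-q}N}\max_x\operatorname{tr}Q(x).$$

What matters is that $\rho$ is only polynomially small in $q$, while the loss per coordinate is exponentially small.

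We use three trace inequalities for PSD matrices $A$ and $H$:

* Hölder: $\operatorname{tr}(AH)\le(\operatorname{tr}A^p)^{1/p}(\operatorname{tr}H^q)^{1/q}$.
* Young: $\operatorname{tr}(AH)\le\frac1p\operatorname{tr}A^p+\frac1q\operatorname{tr}H^q$.
* Lieb–Thirring [16]: $\operatorname{tr}\big((HAH)^t\big)\le\operatorname{tr}(A^tH^{2t})$ for real $t\ge1$.

As in proofs of hypercontractivity, we treat one bit and then induct.

**Lemma 5.3.** *Let $Q_z=\bar Q+z\Delta\in\mathbb S^r_+$ for $z=\pm1$, and let $U(z)$ be the $2r\times r$ matrix with blocks $I$ and $zI/2$. There is $\Sigma\in\mathbb S^{2r}_+$ such that*

$$U(z)^{\mathsf T}\Sigma\,U(z)=\bar Q+z\rho\Delta\quad(z=\pm1),\qquad\operatorname{tr}\Sigma^p\le\mathbf E_z\operatorname{tr}Q_z^p.$$

*Proof.* Both $Q_z$ vanish on the kernel of $\bar Q$, so we may restrict to its range and assume $\bar Q\succ0$. Then $R_z=\bar Q+z\rho\Delta\succeq(1-\rho)\bar Q$ is positive definite.

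*The construction.* We use the factorization familiar from quantum fidelity. The positive definite matrix

$$Y=R_-^{-1/2}\big(R_-^{1/2}R_+R_-^{1/2}\big)^{1/2}R_-^{-1/2}$$

satisfies $YR_-Y=R_+$. Put $L=(Y-I)(Y+I)^{-1}$ and $\tau=\frac14(Y+I)R_-(Y+I)$. Then $L$ is symmetric with eigenvalues in $(-1,1)$, we have $\tau\succ0$, and $R_z=(I+zL)\tau(I+zL)$. Equivalently,

$$\bar Q=\tau+L\tau L,\qquad\rho\Delta=L\tau+\tau L. \tag{3}$$

Let $e$ be an eigenvector of $L$ with eigenvalue $\lambda$. Since $|e^{\mathsf T}\Delta e|\le e^{\mathsf T}\bar Qe$, equation (3) gives $2|\lambda|\le\rho(1+\lambda^2)$. So every eigenvalue of $L$ lies in $[-\rho,\rho]$.

Let $J=(I\ \ 2L)$ and $\Sigma=J^{\mathsf T}\tau J$. The required identity holds because $JU(z)=I+zL$.

*An upper bound for $\Sigma$.* Put $\delta=\operatorname{tr}(\tau^pL^2)\ge0$. The nonzero eigenvalues of $\Sigma$ are those of $H\tau H$, where $H=(I+4L^2)^{1/2}$. Lieb–Thirring and the bound $(1+t)^p\le1+3t$ on $[0,1]$ give

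$$\operatorname{tr}\Sigma^p\le\operatorname{tr}\big(\tau^p(I+4L^2)^p\big)\le\operatorname{tr}\tau^p+12\delta. \tag{4}$$

*A lower bound for $Q_z$.* Put $\eta=1/(2q\rho)$ and

$$Z_z=(I+z\eta L)\,\tau^{p-1}(I+z\eta L).$$

Note that $I+z\eta L\succ0$. By (3),

$$\begin{aligned}\mathbf E_z\operatorname{tr}(Q_zZ_z)&=\operatorname{tr}\big(\bar Q(\tau^{p-1}+\eta^2L\tau^{p-1}L)\big)+\frac{2\eta}\rho\big(\delta+\operatorname{tr}(L\tau L\tau^{p-1})\big)\\&\ge\operatorname{tr}\tau^p+\frac\delta{q\rho^2}.\end{aligned}$$

The inequality uses $\bar Q\succeq\tau$ and the fact that a product of two PSD matrices has nonnegative trace.

For $|\lambda|\le\rho$ we have $\mathbf E_z(1+z\eta\lambda)^{2q}\le\cosh(\lambda/\rho)\le1+\frac{2\lambda^2}{3\rho^2}$. Since $(p-1)q=p$, Lieb–Thirring gives

$$\mathbf E_z\operatorname{tr}Z_z^q\le\operatorname{tr}\tau^p+\frac{2\delta}{3\rho^2}.$$

Young's inequality now yields

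$$\frac1p\,\mathbf E_z\operatorname{tr}Q_z^p\ \ge\ \frac1p\operatorname{tr}\tau^p+\frac\delta{3q\rho^2}\ =\ \frac1p\operatorname{tr}\tau^p+12\delta.$$

Multiply by $p\ge1$ and compare with (4). ∎

*Proof of Theorem 5.2.* Let $U_N(x)$ be the $r2^N\times r$ matrix with blocks $2^{-|S|}\chi_S(x)I$ for $S\subseteq[N]$. We claim that, for every $r$ and $Q$, some PSD matrix $\Sigma$ satisfies

$$T_\rho Q(x)=U_N(x)^{\mathsf T}\Sigma\,U_N(x),\qquad\operatorname{tr}\Sigma^p\le\mathbf E_x\operatorname{tr}Q(x)^p.$$

The case $N=0$ is trivial. For the inductive step write $x=(z,x')$. For each $x'$, apply Lemma 5.3 to $Q(\cdot,x')$ and call the result $Q'(x')\in\mathbb S_+^{2r}$. By linearity of noise,

$$T_\rho Q(z,x')=U(z)^{\mathsf T}\,(T_\rho Q')(x')\,U(z).$$

Also $\mathbf E\operatorname{tr}(Q')^p\le\mathbf E\operatorname{tr}Q^p$. The inductive hypothesis for $Q'$ proves the claim.

Set $F(x)=\Sigma^{1/2}U_N(x)$. Then $\|\hat F(S)\|^2=4^{-|S|}\operatorname{tr}\Sigma_{S,S}$. Let $\Lambda$ be block diagonal with blocks $2^{-|S|}I$. By Hölder,

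$$\sum_S2^{|S|}\|\hat F(S)\|^2=\operatorname{tr}(\Sigma\Lambda)\le(\operatorname{tr}\Sigma^p)^{1/p}\big(r(1+2^{-q})^N\big)^{1/q}.$$

The theorem follows because $\operatorname{tr}Q(x)^p\le(\operatorname{tr}Q(x))^p$. ∎

### 5.3 A Hyperplane Whose Ties Are Hard to Break

Fix the parameters

$$q=10^6,\qquad\theta=\rho/4,\qquad m=q^2\ell,\qquad B=q^{11},\qquad N=Bm=q^{13}\ell.$$

Identify 0/1 vectors with subsets of $[N]$. We need a hyperplane whose points are few but well spread. A random subset-sum equation provides one, and Appendix B gives the second-moment calculation.

**Lemma 5.4.** *For large $\ell$ there is an affine function $W$ with integer coefficients and $\|W\|_1\le4^N$ whose zero set $\mathcal S$ in $\{0,1\}^N$ has these properties:*

1. *$\mathcal S$ is a nonempty family of at most $3q^{26\ell}$ sets, each of size $m$;*
2. *every set of size $\ell$ is contained in at most a $4mB^{-\ell}$ fraction of the members of $\mathcal S$.*

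*Proof of Proposition 4.2.* Take $W$ and $\mathcal S$ from Lemma 5.4. Let $\mathcal G$ consist of all $x$ with $\langle x,s\rangle\le\theta m$ for every $s\in\mathcal S$. Part 1 holds by definition. By Hoeffding's inequality and a union bound,

$$\beta:=\Pr_x[x\notin\mathcal G]\le|\mathcal S|\,e^{-\theta^2m/2}\le3q^{26\ell}e^{-q\ell/1152}.$$

Put $\Gamma=q^{5\ell}$. Since $q/1152-31\ln q>400$,

$$2\Gamma\beta\le6e^{-400\ell}\le\theta. \tag{5}$$

*Adding noise.* Let $r$ be the PSD rank of $M$, and take a factorization $M(s,x)=\operatorname{tr}(A_sQ(x))$ as in Lemma 2.3. Set $Q(x)=0$ outside $\mathcal G$. Define $M_s(x)=2\theta-\langle x,s\rangle/m$ on the whole cube, so that $|M_s|\le2$. Since $2^{-q}N\le\ell\ln2$, Theorem 5.2 gives $F$ with $F^{\mathsf T}F=T_\rho Q$ and

$$\sum_S2^{|S|}\|\hat F(S)\|^2\le2r\cdot2^\ell. \tag{6}$$

Fix $s\in\mathcal S$ and put $G(x)=F(x)A_s^{1/2}$. Then

$$\|G(x)\|^2=T_\rho(M_s\mathbf 1_{\mathcal G})(x)\le2.$$

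*The test function.* Let

$$D=\sum_{I\subseteq s,\ |I|\le2\ell}\chi_I.$$

It satisfies $|D|\le\big(em/(2\ell)\big)^{2\ell}\le\Gamma$ and $\mathbf E[D\cdot T_\rho M_s]=2\theta-\rho=-2\theta$. Noise contracts the $L_1$ norm, so inserting $\mathbf 1_{\mathcal G}$ changes this expectation by at most $2\Gamma\beta$. By (5),

$$\mathbf E\big[D\,\|G\|^2\big]\le-\theta. \tag{7}$$

Split $G=G^{\rm lo}+G^{\rm hi}$, where $G^{\rm lo}$ keeps the characters with $|S\cap s|\le\ell$. Every character of $\|G^{\rm lo}\|^2$ meets $s$ in at most $2\ell$ coordinates. For such a character $\chi$, the value $\mathbf E[D\chi]$ is the mean of $\chi$ conditioned on $x_i=1$ for all $i\in s$. Hence

$$\mathbf E\big[D\,\|G^{\rm lo}\|^2\big]\ge0. \tag{8}$$

Now $\|G\|^2-\|G^{\rm lo}\|^2=\langle G^{\rm hi},G+G^{\rm lo}\rangle$. By Parseval, $\mathbf E\|G+G^{\rm lo}\|^2\le4\,\mathbf E\|G\|^2\le8$. Combining (7) and (8) with Cauchy–Schwarz and $A_s\preceq rI$ gives

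$$\theta^2\le8\Gamma^2\,\mathbf E\|G^{\rm hi}\|^2\le8\Gamma^2r\sum_{S:\,|S\cap s|>\ell}\|\hat F(S)\|^2. \tag{9}$$

*Averaging over $s$.* The function $F$ does not depend on $s$. For uniform $s\in\mathcal S$, a union bound over the $\ell$-subsets of $S$ gives

$$\Pr_s\big[|S\cap s|>\ell\big]\le2^{|S|}\cdot4mB^{-\ell}.$$

Average (9) over $s$ and apply (6):

$$\theta^2\le8q^{10\ell}r\cdot4mq^{-11\ell}\cdot2r\,2^\ell=64\,m\,r^2(2/q)^\ell.$$

Since $m=q^2\ell$ and $q/2>4$, this forces $r\ge2^\ell$ for all large $\ell$. ∎

## Appendix A. Two Facts About PSD Rank

*Proof of Lemma 2.2.* Write $K=\pi(\mathcal A\cap\mathbb S^r_+)$. The range of a feasible matrix of maximum rank contains the range of every feasible matrix. Restricting to it, we may assume that $\mathcal A$ contains a positive definite matrix.

Strong duality then gives $Q_x\succeq0$ and $c_x\ge0$ with $\lambda_x(\pi(A))=\operatorname{tr}(AQ_x)+c_x$ for all $A\in\mathcal A$. Choose a feasible preimage $A_s$ of each $y_s$. The matrices $A_s\oplus1$ and $Q_x\oplus c_x$ are the required factors. ∎

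*Proof of Lemma 2.3.* By minimality of $r$, the matrices $A_s$ have no common kernel. Let $\bar A\succ0$ maximize the determinant over their convex hull. Replace $A_s$ by $\bar A^{-1/2}A_s\bar A^{-1/2}$ and $Q_x$ by $\bar A^{1/2}Q_x\bar A^{1/2}$, so that $\bar A=I$.

The derivative of $\log\det((1-t)I+tA_s)$ at $t=0$ is $\operatorname{tr}A_s-r$, and it is nonpositive. Hence $A_s\preceq rI$. Moreover, $\operatorname{tr}Q_x=\operatorname{tr}(\bar AQ_x)$ is a convex combination of entries of $M$. ∎

## Appendix B. Proof of Lemma 5.4

We have $\binom Nm\ge B^m\ge q^{26\ell}$. Put $R=\lfloor\binom Nmq^{-26\ell}\rfloor$ and $\nu=\binom Nm/R$, so that $q^{26\ell}\le\nu\le2q^{26\ell}$. Choose $w_0,\dots,w_N$ independently and uniformly from $\{0,\dots,R-1\}$, and let

$$\mathcal S_0=\Big\{s\subseteq[N]:\ |s|=m,\ \ w_0+\sum_{i\in s}w_i\equiv0\pmod R\Big\}.$$

The events $s\in\mathcal S_0$ have probability $1/R$ and are pairwise independent. Indeed, for $s\ne s'$ the difference of the two sums is uniform modulo $R$ and does not involve $w_0$.

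By Chebyshev's inequality, $\nu/2\le|\mathcal S_0|\le3\nu/2$ except with probability $4/\nu$. For a fixed $\ell$-set, the number of members of $\mathcal S_0$ containing it has mean and variance at most $\nu B^{-\ell}$. This number therefore exceeds $2\nu B^{-\ell}$ with probability at most $B^\ell/\nu$. There are $\binom N\ell\le q^{14\ell}$ such sets, and

$$(4+q^{14\ell}B^\ell)/\nu<1.$$

So some choice of the $w_i$ meets all these bounds. Fix one.

On $\mathcal S_0$, the integer $\sum_{i\in s}w_i$ lies in $[0,mR)$ and in one residue class modulo $R$. It therefore takes at most $m$ values. Let $t$ be the most frequent value, and let $\mathcal S\subseteq\mathcal S_0$ consist of the sets attaining it. Then $\nu/(2m)\le|\mathcal S|\le3q^{26\ell}$, and each $\ell$-set lies in at most a $4mB^{-\ell}$ fraction of the members of $\mathcal S$.

Finally, put

$$W(u)=(N+1)\Big(\sum_{i=1}^Nw_iu_i-t\Big)+\Big(\sum_{i=1}^Nu_i-m\Big).$$

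On the cube the second bracket has absolute value at most $N$, so $W$ vanishes only when both brackets do. Its zero set is therefore $\mathcal S$. Since $R\le2^N$, we have $\|W\|_1=O(N^22^N)\le4^N$ for large $N$. ∎
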